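# Mountain climbing without backtracking: polynomial-size balanced-chain systems and full-rank branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a family of $n^{O(1)}$ subsets of $[n]$ with the following property. Any $n$ numbers in $[-1,1]$ with sum zero can be ordered so that every prefix belongs to the family and has sum $O(1)$. The same holds for isotropic vectors in any fixed dimension. This is a monotone version of the mountain-climbing lemma of Frieze and Pegden. It settles the balanced-chain problem of Fabris, Limaye, Srinivasan and Yehudayoff, whose bound was $n^{O(\log n/\log\log n)}$. As a consequence, polynomial-size multilinear and set-multilinear branching programs can have maximal rank under every partition of the variables. So neither the min-partition rank method nor its lopsided variant can prove superpolynomial lower bounds for these models.

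## 1. Introduction

### The problem

A *maximal chain* is a sequence $\varnothing=X_0\subset X_1\subset\dots\subset X_n=[n]$ with $|X_k|=k$. For a function $f$ on $[n]$, write $f(X)=\sum_{i\in X}f(i)$. For even $n$, let $N(n)$ be the least size of a family of subsets of $[n]$ that contains, for every $f:[n]\to\{\pm1\}$ with $f([n])=0$, a maximal chain with $|f(X_k)|\le1$ for all $k$. Is $N(n)$ polynomial?

The question comes from algebraic complexity. A multilinear polynomial is *full-rank* if its coefficient matrix is nonsingular for every partition of the variables into two halves. Raz's min-partition rank method derives lower bounds from this property. Full-rank polynomials need multilinear formulas of size $n^{\Omega(\log n)}$, but can have polynomial-size multilinear circuits [R, RY].

The intermediate model is the syntactically multilinear algebraic branching program (ABP), for which the best lower bounds are about quadratic [AKV]. If full rank forced superpolynomial ABP size, it would separate multilinear ABPs from multilinear circuits. Fabris, Limaye, Srinivasan and Yehudayoff [FLSY] related this question to balanced chains and asked for the growth of $N(n)$.

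### Previous results

The best established bounds I know are
$$\Omega(n^2)\le N(n)\le n^{O(\log n/\log\log n)}.$$
The lower bound follows from [AKV], and the upper bound is from [FLSY]. Dvir, Malod, Perifel and Yehudayoff [DMPY] gave polynomial-size ABPs that have full rank on a restricted class of partitions.

Kush [K] announced $N(n)=n^{O(1)}$, but the proof in the April 2026 version has a gap. It greedily chooses between the next elements of two lists. Its Lemma 4.1 bounds by $1/4$ the conditional probability that both candidates have the wrong sign, treating both as fresh samples. However, the rejected candidate remains a candidate. After a step at which both signs were wrong, the conditional probability is about $1/2$. I recall this gap being acknowledged, but I have not checked the May 2026 revision.

Our proof is independent of [K]. Theorem 1, Corollary 2 for $r\ge3$, and Theorem 3 for unequal part sizes also go beyond the results announced there.

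### New results

Norms are Euclidean and logarithms are binary. An *isotropic system* is a sequence $v_1,\dots,v_n\in\mathbb R^d$ with
$$\|v_i\|\le1,\qquad \sum_i v_i=0,\qquad \sum_i v_iv_i^{\mathsf T}=\Lambda I\quad\text{for some }\Lambda\ge0 .$$
For $d=1$ the last condition is automatic, so every zero-sum sequence in $[-1,1]$ qualifies.

**Theorem 1.** For every $d\ge1$ there is an integer $K=K(d)$ such that the following holds for all $n\ge2$. There is a family $\mathcal X$ of at most $n^K$ subsets of $[n]$ that contains, for every isotropic system $v$ in $\mathbb R^d$, a maximal chain with $\|v(X_k)\|\le K$ for all $k$.

**Corollary 2.** Fix $r\ge2$ and let $r$ divide $n$. There is a family of $n^{O_r(1)}$ subsets of $[n]$ that contains, for every colouring of $[n]$ with $r$ classes of equal size, a maximal chain adding the colours in the order $1,2,\dots,r,1,2,\dots,r,\dots$. In particular,
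$$N(n)=n^{O(1)}.$$

For the algebraic statement, take disjoint sets of variables $V_i=\{x_{i,a}:a\in\{0,1\}^{b_i}\}$ for $i\in[n]$. A polynomial $P$ is *set-multilinear* if each monomial is a product of one variable from each $V_i$. For $Y\subseteq[n]$, let $M_Y(P)$ be its coefficient matrix. The rows are indexed by the set-multilinear monomials on the parts in $Y$, and the columns by those on the parts in $\bar Y=[n]\setminus Y$.

A *set-multilinear ABP* is a layered acyclic graph with a source and a sink. Each edge is labelled by a linear form in one $V_i$, and each source–sink path uses each part exactly once. It computes the sum over these paths of the product of the labels.

**Theorem 3.** Let $1\le b_i\le b$ for all $i$, and let $\mathbb F$ be a field with more than $n2^{n(b+1)}$ elements, for example any infinite field. There is a set-multilinear ABP over $\mathbb F$ of size $(n2^b)^{O(1)}$ whose polynomial $P$ satisfies
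$$\operatorname{rank}M_Y(P)=\min\Big(\prod_{i\in Y}|V_i|,\ \prod_{i\notin Y}|V_i|\Big)\qquad\text{for every }Y\subseteq[n].$$
In particular, for even $n$, some full-rank multilinear polynomial in $n$ variables has a syntactically multilinear ABP of size $n^{O(1)}$.

Any argument that uses only lower bounds on the ranks of the matrices $M_Y$ applies to this $P$, so it cannot give a superpolynomial ABP lower bound. This includes the lopsided rank measure of Limaye, Srinivasan and Tavenas [LST], where the part sizes are different powers of two.

### The idea and its sources

Frieze and Pegden [FP, §2.2] need to transform one graph partition into another, block by block, while keeping an additive quantity nearly constant. They interpolate the block sums continuously and let two mountain climbers move along the zero level set. For zero-sum labels in $[-1,1]$ on a cycle, this gives a sequence of arcs from $\varnothing$ to $[n]$, changing one element at a time, with all sums bounded. (Mountain climbing was used for canonical paths earlier, in [BRVV].)

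There are only $O(n^2)$ arcs, so this would solve the balanced-chain problem if elements could also be removed. But the climbers must backtrack, and chains of intervals provably do not suffice [FLSY].

We keep their strategy of moving through exactly balanced states in which only boundedly many blocks are partly taken. We replace backtracking by a change of scale: when no further state fits between two consecutive ones, we halve the blocks. Being unable to insert a state forces an inequality on the block sums (Section 3). For randomly placed elements, this inequality can hold at all scales only on $O(\log n)$ blocks *in total* (Section 4). Each state is then described by $O(\log n)$ bits.

The passage from a random arrangement to a universal family follows [FLSY]. The proof of Theorem 3 combines their use of generic coefficients with the word polynomials of [LST].

## 2. Preliminaries

We use three standard facts.

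**(V) Vertices.** A vertex of a polytope cut out of $[0,1]^m$ by $d$ linear equations has at most $d$ coordinates in $(0,1)$.

**(S) Steinitz lemma [GS].** Vectors in $\mathbb R^d$ with norms at most $\rho$ and sum zero can be ordered so that every partial sum has norm at most $d\rho$.

**(B) Anticoncentration.** Suppose a sum of independent real random variables, each within $1$ of its mean, has variance $\tau^2>0$. Then it lies in any given interval of length $\ell$ with probability at most $(\ell+2)/\tau$. Indeed, by the Berry–Esseen theorem its distribution function is within $1/\tau$ of the corresponding Gaussian one.

### Blocks and trees

A *block of level $j$* is a dyadic interval $[a2^{-j},(a+1)2^{-j})\subseteq[0,1)$. Its two halves are its *children*. A *tree* is a nonempty finite set of blocks that is closed under taking parents. The number of trees with $t$ blocks is a Catalan number, hence at most $4^t$.

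The *cells* of a tree are the children of its blocks that are not themselves in the tree. A tree with $t$ blocks has $t+1$ cells, and they partition $[0,1)$.

### The random family

Choose independent uniform points $U_1,\dots,U_n\in[0,1)$. They are almost surely distinct. For $D\subseteq[0,1)$ put $\iota(D)=\{i:U_i\in D\}$. For a function $g$ on $[n]$, abbreviate $g(\iota(D))$ to $g(D)$. Independently, choose $q=\lceil\log n\rceil+4$ independent uniformly random orderings of $[n]$.

Let $\mathcal F(T)$ consist of all sets
$$\iota(D)\cup\big(\iota(D')\cap J\big),$$
where $D$ and $D'$ are unions of cells of a common tree with at most $T$ blocks, and $J$ is a prefix of one of the $q$ orderings. Then
$$|\mathcal F(T)|\le q(n+1)\sum_{t\le T}4^t4^{t+1}\le q(n+1)16^{T+1}.\tag{1}$$

This family does not depend on $v$. The main work is to prove the following.

**Proposition 4.** There are constants $C$ and $K_0$, depending only on $d$, such that the following holds for each fixed isotropic system $v$. With probability at least $1/2$, the family $\mathcal F(C\log n)$ contains a maximal chain with $\|v(X_k)\|\le K_0$ for all $k$.

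Until this is proved, fix $v$. Note that $\sum_i\|v_i\|^2=d\Lambda$, so $\Lambda\le n$. Put
$$\varepsilon=\tfrac1{24}\,(20\cdot2^{d+5})^{-8},\qquad \sigma_j=\sqrt{\Lambda2^{-j}} .$$
Let $L$ be the largest $j\ge0$ with $\sigma_j\ge1/\varepsilon$, or $L=0$ if there is none. Then
$$L\le\log n,\qquad \sigma_L^2<2/\varepsilon^2,\qquad \sigma_j\ge1/\varepsilon\ \text{ for }1\le j\le L.\tag{2}$$

## 3. Climbing at successive scales

This section is deterministic: the points $U_i$ are fixed.

For $x:[0,1)\to[0,1]$, put $v(x)=\sum_i x(U_i)v_i$. Call $x$ a *camp of level $j$* if

- $x$ is constant on each block of level $j$;
- $v(x)=0$;
- $0<x<1$ on at most $d$ blocks of level $j$, called the *open* blocks of $x$.

Write $x\lhd y$ if $y=1$ wherever $x>0$. This implies $x\le y$. A *route of level $j$* is a sequence
$$0=x_0\lhd x_1\lhd\dots\lhd x_p=1$$
of camps of level $j$ in which consecutive camps are distinct. It is *maximal* if no further camp can be inserted.

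Along a route, the number of blocks with $x>0$ plus the number with $x=1$ strictly increases. So $p\le2^{j+1}$, and every route extends to a maximal one.

The *window* of consecutive camps $x\lhd y$ is the set of level-$j$ blocks on which $x<1$ and $y>0$. It is nonempty, and it contains the open blocks of both camps.

Call a nonempty set $W$ of blocks of one level *stuck* if some unit vector $u$ satisfies
$$\sum_{B\in W}|\langle u,v(B)\rangle|\le4d\,\max_{B\in W}\|v(B)\|.\tag{3}$$

**Lemma 5.** Every window of a maximal route is stuck.

*Proof.* Suppose the window $W$ of $x\lhd y$ is not stuck, and let $M=\max_{B\in W}\|v(B)\|$. Then $M>0$ and $|W|>4d$.

Let $G$ be the set of blocks on which $x=0$ and $y=1$. The set $W\setminus G$ consists of the open blocks of $x$ and $y$, so it has at most $2d$ members. Hence $|G|\ge2d+1\ge d+2$, and
$$\sum_{B\in G}|\langle u,v(B)\rangle|>2dM\quad\text{for every unit vector }u.\tag{4}$$

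Let $Q\cong[0,1]^G$ be the set of blockwise constant functions that equal $1$ where $x>0$, equal $0$ where $y<1$, and take any values in $[0,1]$ on $G$. Every $z\in Q$ satisfies $x\lhd z\lhd y$.

Let $\bar z$ be the centre of $Q$. It differs from $(x+y)/2$ only on $W\setminus G$, and there by at most $1/2$. Since $v(x)=v(y)=0$, we have $\|2v(\bar z)\|\le2dM$.

The left side of (4) is the support function of the convex set $\{\sum_{B\in G}\theta_Bv(B):\theta\in[-1,1]^G\}$. By compactness of the sphere, this set contains a ball about the origin of radius greater than $2dM$. So there is $\theta\in(-1,1)^G$ with $\sum_{B\in G}\theta_Bv(B)=-2v(\bar z)$.

The point $z=\bar z+\theta/2$ lies in the interior of $Q$ and has $v(z)=0$. Therefore the polytope $\{z\in Q:v(z)=0\}$ has dimension at least $|G|-d\ge2$, and so has at least three vertices. One of them differs from both $x$ and $y$. By (V) it is a camp, and it can be inserted between $x$ and $y$. This contradicts maximality. ∎

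Call a tree *stuck* if its deepest level is $L$ and, for each $1\le j\le L$, its blocks of level $j$ form a stuck set.

**Lemma 6.** There is a route of level $L$ such that every consecutive pair $x\lhd y$ has a stuck tree $\mathcal T$ with these properties:

1. the level-$L$ blocks of $\mathcal T$ form the window of $x\lhd y$;
2. the set $\{x=1\}$ is a union of cells of $\mathcal T$ of level at most $L$.

*Proof.* Let $\mathcal R_0$ be the route $0\lhd1$. We construct $\mathcal R_j$ from $\mathcal R_{j-1}$.

For each camp $x$ of $\mathcal R_{j-1}$, let its values on the children of its open blocks vary in $[0,1]$, subject to $v(x)=0$. This gives a nonempty polytope. Let $x'$ be a vertex of it. By (V), $x'$ is a camp of level $j$, and it agrees with $x$ wherever $x\in\{0,1\}$. In particular $x\lhd y$ implies $x'\lhd y'$. Replace each $x$ by $x'$, delete consecutive repetitions, and extend to a maximal route $\mathcal R_j$.

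For every consecutive pair $\tilde x\lhd\tilde y$ in $\mathcal R_j$ there is a consecutive pair $x\lhd y$ in $\mathcal R_{j-1}$ with $x'\le\tilde x\le\tilde y\le y'$. Hence
$$\{x=1\}\subseteq\{\tilde x=1\},\qquad \{y=0\}\subseteq\{\tilde y=0\}.\tag{5}$$

Now start from a consecutive pair $x\lhd y$ in $\mathcal R_L$ and trace it back. This gives pairs $x^j\lhd y^j$ in $\mathcal R_j$, with windows $W_j$, for $0\le j\le L$. By (5), each block of $W_j$ is a child of a block of $W_{j-1}$. So $\mathcal T=W_0\cup\dots\cup W_L$ is a tree. It is stuck by Lemma 5, and property 1 holds.

A cell of level $j\le L$ is not in $W_j$, so on it either $x^j=1$ or $y^j=0$. By (5), $x$ is identically $1$ or identically $0$ on that cell. All other cells lie inside blocks of $W_L$, where $x<1$. This proves property 2. ∎

## 4. Stuck trees are small

We show that the right side of (3), suitably normalised and summed over levels, is small compared with the size of a large tree. A large stuck tree must then contain many blocks with unusually small projections, which is unlikely. We repeatedly use $\sum_{t\ge1}20^{-t}=1/19$.

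**Lemma 7.** For every $\eta>0$ there is $C_1=C_1(d,\eta)$ such that the following holds with probability at least $18/19$. For every tree $\mathcal T$ and all $B_1,\dots,B_L\in\mathcal T$ with $B_j$ of level $j$,
$$\sum_{j=1}^L\frac{\|v(B_j)\|}{\sigma_j}\le\eta|\mathcal T|+C_1\log n .$$

*Proof.* We may assume $L\ge1$. Fix the blocks $B_j$ and signed coordinate vectors $e_1,\dots,e_L$. Put
$$Z=\sum_j\frac{\langle e_j,v(B_j)\rangle}{\sigma_j}=\sum_iZ_i,\qquad Z_i=\sum_j\frac{\langle e_j,v_i\rangle\mathbf 1_{B_j}(U_i)}{\sigma_j}.$$
The $Z_i$ are independent, and $\mathbb EZ=0$ because $\sum_iv_i=0$.

Let $\psi=\sum_j\mathbf 1_{B_j}/\sigma_j$. The numbers $1/\sigma_j$ form a geometric sequence with ratio $\sqrt2$, so at each point this sum is at most four times its largest term. Thus $\psi\le4$ and $\psi^2\le16\sum_j\mathbf 1_{B_j}/\sigma_j^2$. Since $|Z_i|\le\|v_i\|\psi(U_i)$, we obtain
$$|Z_i|\le4,\qquad \sum_i\mathbb EZ_i^2\le d\Lambda\cdot\frac{16L}{\Lambda}=16dL .$$
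The inequality $e^y\le1+y+y^2e^{|y|}$ now gives
$$\mathbb Ee^{\theta Z}\le\exp\big(16d\theta^2e^{4\theta}L\big)\qquad(\theta>0).$$

Choose $\theta$ with $e^{\theta\eta/\sqrt d}=320d$, and put $C_1=16d^{3/2}\theta e^{4\theta}$. By Markov's inequality and $L\le\log n$,
$$\Pr\big[\sqrt d\,Z>\eta t+C_1\log n\big]\le(320d)^{-t}.$$

There are at most $4^t2^t(2d)^t=(16d)^t$ choices of a tree with $t$ blocks, blocks $B_j$ in it, and vectors $e_j$. Every $a\in\mathbb R^d$ satisfies $\|a\|\le\sqrt d\,\langle e,a\rangle$ for some signed coordinate vector $e$. A union bound over all these choices and all $t$ completes the proof. ∎

**Lemma 8.** There is $C_2=C_2(d)$ such that, with probability at least $16/19$, every stuck tree has at most $C_2\log n$ blocks.

*Proof.* If $L=0$, the only stuck tree has one block. So assume $L\ge1$, which gives $\Lambda\ge\varepsilon^{-2}$.

**Step 1: both halves carry variance.** Let $\mathcal G$ be the event that, for each of the two blocks $H$ of level $1$ and every unit vector $u$,
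$$\sum_{i\in\iota(H)}\langle u,v_i\rangle^2\ge\Lambda/4 .$$
The matrix $A=\sum_{i:U_i<1/2}v_iv_i^{\mathsf T}-\frac\Lambda2I$ has expected squared Frobenius norm $\frac14\sum_i\|v_i\|^4\le d\Lambda/4$. The corresponding matrix for the other half is $-A$. So $\mathcal G$ holds whenever $\|A\|_F\le\Lambda/4$, and it fails with probability at most $4d/\Lambda\le4d\varepsilon^2<1/19$.

**Step 2: a large stuck tree gives a certificate.** Put $\eta=\varepsilon/(64d)$ and assume the conclusion of Lemma 7. Choose $C_2$ so that every $t>C_2\log n$ satisfies
$$t\ge4,\qquad (C_1+1)\log n\le\eta t,\qquad (3/\varepsilon)^{d\log n}\le2^t .$$
For each integer $m\ge1$, fix in advance an $(\varepsilon/m)$-net $\mathcal N_m$ of the unit sphere with at most $(3m/\varepsilon)^d$ points.

Suppose $\mathcal T$ is a stuck tree with $t>C_2\log n$ blocks and levels $W_0,\dots,W_L$. For $1\le j\le L$ put
$$m_j=1+\Big\lfloor\max_{B\in W_j}\|v(B)\|/\sigma_j\Big\rfloor .$$
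By Lemma 7, $\sum_jm_j\le2\eta t\le t$.

Let $u$ witness (3) for $W_j$. At most $4dm_j/\varepsilon$ blocks of $W_j$ have $|\langle u,v(B)\rangle|>\varepsilon\sigma_j$. Call these blocks exceptional. Choose $u_j\in\mathcal N_{m_j}$ within $\varepsilon/m_j$ of $u$. Every non-exceptional block $B\in W_j$ satisfies
$$|\langle u_j,v(B)\rangle|\le2\varepsilon\sigma_j .\tag{6}$$
Over all levels there are at most $8d\eta t/\varepsilon=t/8$ exceptional blocks.

At most $(t-1)/2$ blocks have both children in $\mathcal T$. So at least $(t-1)/2-t/8\ge t/4$ blocks other than the root satisfy (6) and have a child outside $\mathcal T$. At least $t/8$ of these lie in the same half of $[0,1)$.

Accordingly, define a *certificate of size $t$* to consist of:

- a tree $\mathcal T$ with $t$ blocks and deepest level $L$;
- positive integers $m_1,\dots,m_L$ with sum at most $t$, and vectors $u_j\in\mathcal N_{m_j}$;
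- a set $\mathcal S\subseteq\mathcal T$ of at least $t/8$ blocks, all in the same half of $[0,1)$, each with a child outside $\mathcal T$.

This definition does not involve the points $U_i$. Say that a certificate *holds* if every block of $\mathcal S$ satisfies (6), with $j$ its level. We have shown that a large stuck tree gives a certificate that holds.

Using $m_j\le2^{m_j}$, the number of certificates of size $t>C_2\log n$ is at most
$$4^t\cdot2^t\cdot(3/\varepsilon)^{dL}2^{dt}\cdot2^t\le2^{(d+5)t}.\tag{7}$$

**Step 3: a fixed certificate is unlikely to hold.** List $\mathcal S$ as $B_1,B_2,\dots$ in order of nonincreasing level. Let $B_k^*$ be a child of $B_k$ outside $\mathcal T$.

The block $B_k^*$ is disjoint from $B_1,\dots,B_{k-1}$. This is clear for those at the same level as $B_k$. A deeper one that met $B_k^*$ would be contained in it, which would force $B_k^*\in\mathcal T$.

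Put $E_k=(B_1\cup\dots\cup B_k)\setminus B_k^*$, and let $j$ be the level of $B_k$. Let $\mathcal A_k$ be the event that $B_k$ satisfies (6) and
$$\sum_{i\notin\iota(E_k)}\langle u_j,v_i\rangle^2\ge\Lambda/4 .\tag{8}$$
Since $E_k$ lies in one half of $[0,1)$, the event $\mathcal G$ implies (8).

Condition on the set $\iota(E_k)$ and on the positions of its points. As $E_k$ contains $B_1,\dots,B_{k-1}$, this determines $\mathcal A_1,\dots,\mathcal A_{k-1}$. It also determines $v(B_k\setminus B_k^*)$ and whether (8) holds. Each remaining point falls in $B_k^*$ independently, with probability
$$p=\frac{2^{-j-1}}{1-|E_k|}\in\big[2^{-j-1},\tfrac12\big],$$
where $|E_k|\le1/2$ denotes length.

If (8) holds, the conditional variance of $\langle u_j,v(B_k^*)\rangle$ is at least $p(1-p)\Lambda/4\ge\sigma_j^2/16$. By (B) and (2), the conditional probability of (6) is then at most
$$\frac{4\varepsilon\sigma_j+2}{\sigma_j/4}\le24\varepsilon .$$
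Hence
$$\Pr[\mathcal G\text{ occurs and the certificate holds}]\le\Pr\Big[\bigcap_k\mathcal A_k\Big]\le(24\varepsilon)^{t/8}=(20\cdot2^{d+5})^{-t}.$$

By (7), these probabilities sum to at most $1/19$ over all certificates of size greater than $C_2\log n$. Adding the failure probabilities of $\mathcal G$ and of Lemma 7 proves the lemma. ∎

### Below level $L$

Below level $L$ anticoncentration may fail. There it is enough to subdivide until all sums are bounded.

Let $\Gamma$ consist of the following $2d+1$ functions on $[n]$: the coordinates of $v_i$, their negatives, and $\|v_i\|^2$. Fix $R=R(d)\ge1$ with
$$(2d+1)\,e^{2d/\varepsilon^2}\,2^{-R}\le80^{-2}.$$
Call a block $B$ *rough* if $g(B)>R$ for some $g\in\Gamma$.

**Lemma 9.** With probability at least $18/19$, the following holds for every tree $\mathcal T$. If all its blocks of level greater than $L$ are rough, then there are at most $|\mathcal T|/2$ of them.

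*Proof.* For $g\in\Gamma$ and $\theta\ge0$ we have
$$\sum_i\big(e^{\theta g(i)}-1\big)\le e^\theta d\Lambda .$$
For a signed coordinate, use $e^{\theta y}-1\le\theta y+e^\theta y^2$ on $[-1,1]$ together with $\sum_ig(i)=0$. For $g(i)=\|v_i\|^2$, use $e^{\theta y}-1\le e^\theta y$ on $[0,1]$.

Let $B_1,\dots,B_k$ be disjoint blocks of levels $L+h_1,\dots,L+h_k$, with all $h_l\ge1$. Fix $g_1,\dots,g_k\in\Gamma$, and define $\theta_l$ by $e^{\theta_l}=2^{h_l}$. By independence of the points and disjointness of the blocks,
$$\mathbb E\exp\Big(\sum_l\theta_lg_l(B_l)\Big)=\prod_i\Big(1+\sum_l2^{-L-h_l}\big(e^{\theta_lg_l(i)}-1\big)\Big)\le e^{kd\sigma_L^2}\le e^{2dk/\varepsilon^2}.$$
Markov's inequality and a union bound over the $g_l$ give
$$\Pr[\text{all }B_l\text{ are rough}]\le\prod_l(2d+1)e^{2d/\varepsilon^2}2^{-Rh_l}\le80^{-2\sum_lh_l}.$$

Now fix a tree with $t$ blocks, more than $t/2$ of which have level greater than $L$. Apply the last bound to its leaves of level greater than $L$. These leaves are disjoint. Every block of the tree of level greater than $L$ contains one of them, so $\sum_lh_l>t/2$. They are therefore all rough with probability at most $80^{-t}$. Sum over the at most $4^t$ trees and over $t$. ∎

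Start with the blocks of level $L$, and repeatedly split any rough block into its two children. Call the resulting blocks *pieces*. The process terminates because a block with at most one point is not rough. Put $\rho=(\sqrt d+8)R$.

**Lemma 10.** With probability at least $15/16$, for every piece $B$ one of the $q$ random orderings satisfies $\|v(\iota(B)\cap J)\|\le\rho$ for all its prefixes $J$.

*Proof.* Condition on the points $U_i$. Let $B$ be a piece with $m\ge2$ points, the other cases being trivial. Since $B$ is not rough, $\|v(B)\|\le\sqrt d\,R$ and $\sum_{i\in\iota(B)}\|v_i\|^2\le R$.

Order these $m$ vectors uniformly at random. Let $S_k$ be the sum of the first $k$, minus $\frac kmv(B)$. Then
$$\mathbb E\|S_k\|^2=\frac{k(m-k)}{m(m-1)}\sum_{i\in\iota(B)}\Big\|v_i-\frac{v(B)}m\Big\|^2\le R,$$
and $S_k/(m-k)$ is a martingale for $0\le k<m$. Doob's $L^2$ inequality gives $\mathbb E\max_{k\le m/2}\|S_k\|^2\le16R$. Reversing the order gives the same bound for $k\ge m/2$.

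So with probability at least $1/2$ we have $\max_k\|S_k\|\le8\sqrt R$, and then all partial sums have norm at most $\rho$. At most $n$ pieces contain a point, and $n2^{-q}\le1/16$. ∎

## 5. Proof of Theorem 1

*Proof of Proposition 4.* The conclusions of Lemmas 8, 9 and 10 hold together with probability at least $1-4/19-1/16>1/2$. Assume that they do, and take the route from Lemma 6.

**Rounding the camps.** For each camp $x$, let its values on the pieces of its open blocks vary in $[0,1]$, subject to $v(x)=0$. Take a vertex of this polytope and round its fractional values down to $0$. By (V) there are at most $d$ such values. We obtain a set $D_x\subseteq[0,1)$, consisting of $\{x=1\}$ and some pieces of the open blocks of $x$, with
$$\|v(D_x)\|\le d\rho .$$
The first of these sets is empty and the last is $[0,1)$. For consecutive camps $x\lhd y$ we have $D_x\subseteq D_y$, and $D_y\setminus D_x$ is a union of pieces of blocks in their window.

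**Filling the gaps.** Suppose $D_y\setminus D_x$ consists of $m\ge1$ pieces, with sums $a_1,\dots,a_m$ and mean $\bar a$. The vectors $a_l-\bar a$ have norm at most $2\rho$ and sum zero. Order them by (S), and add the pieces to $D_x$ in that order.

After $l$ pieces, the sum is within $2d\rho$ of $(1-\frac lm)v(D_x)+\frac lmv(D_y)$. So it has norm at most $3d\rho$. Within each piece, add the elements one at a time in the order given by Lemma 10.

Doing this for all consecutive pairs produces a maximal chain whose sums have norm at most $K_0=(3d+1)\rho$.

**The chain lies in the family.** Consider the part of the chain between $\iota(D_x)$ and $\iota(D_y)$. Let $\mathcal T$ be the stuck tree of $x\lhd y$. Form $\mathcal T^+$ by adding every block that was split when the blocks of the window were cut into pieces. Then $\mathcal T^+$ is a tree, its blocks of level at most $L$ are exactly those of $\mathcal T$, and its deeper blocks are rough. By Lemmas 9 and 8,
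$$|\mathcal T^+|\le2|\mathcal T|\le2C_2\log n .$$

Every piece inside the window is a union of cells of $\mathcal T^+$. So is $\{x=1\}$, by Lemma 6. Each set in this part of the chain has the form $\iota(D)\cup(\iota(D')\cap J)$. Here $D$ is the union of $\{x=1\}$ and some of these pieces, $D'$ is empty or one of these pieces, and $J$ is a prefix of one of the $q$ orderings. Hence the set belongs to $\mathcal F(2C_2\log n)$. ∎

*Proof of Theorem 1.* Partition $[-1,1]^{nd}$ into $(2nd)^{nd}$ cubes of side $1/(nd)$. From each cube that contains an isotropic system, choose one as its representative. Two systems $v,v'$ in the same cube satisfy $\|v(X)-v'(X)\|\le1$ for all $X\subseteq[n]$.

Let $\mathcal X$ be the union of $\lceil nd\log(2nd)\rceil+n$ independent copies of $\mathcal F(C\log n)$. By Proposition 4 and a union bound, with probability at least $1-2^{-n}$ every representative has a maximal chain in $\mathcal X$ with sums of norm at most $K_0$. Then every isotropic system has one with sums of norm at most $K_0+1$. By (1), $|\mathcal X|=n^{O_d(1)}$. ∎

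## 6. Consequences

*Proof of Corollary 2.* Give each element of colour $c$ the vector $e_c-\frac1r(1,\dots,1)$, where $e_c$ is the $c$th standard basis vector of $\mathbb R^r$. These vectors form an isotropic system in the $(r-1)$-dimensional space of vectors with coordinate sum zero. With $K=K(r-1)$, Theorem 1 gives a chain in which $X_k$ contains between $k/r-K$ and $k/r+K$ elements of each colour.

Define a new chain $(X'_k)$ that takes the colours cyclically and keeps the old order within each colour. Both $X_k$ and $X'_k$ meet each colour class in an initial segment of that order. The lengths of the two segments differ by at most $K+1$, so $|X_k\triangle X'_k|\le r(K+1)$.

Enlarge $\mathcal X$ to contain all sets within this Hamming distance of one of its members. This multiplies its size by at most $(n+1)^{r(K+1)}$. For $r=2$ the signs along the new chain alternate, so $N(n)=n^{O(1)}$. ∎

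*Proof of Theorem 3.* Take $\mathcal X$ and $K$ from Theorem 1 with $d=1$.

**The program.** The nodes are the pairs $(X,\alpha)$, where $X\in\mathcal X$ and $\alpha$ is a binary string of length at most $Kb$. The source and sink are $\varnothing$ and $[n]$, each paired with the empty string.

Whenever $i\notin X$ and both $X$ and $X\cup\{i\}$ are in $\mathcal X$, join every $(X,\alpha)$ to every $(X\cup\{i\},\alpha')$. Label such an edge $e$ by $\sum_a\xi_{e,a}x_{i,a}$, where the $\xi_{e,a}$ are indeterminates. Discard nodes on no source–sink path. This is a set-multilinear ABP with at most $n^K2^{Kb+1}$ nodes. Call its polynomial $P_\xi$.

**One partition.** Fix $Y$. By symmetry, assume $m:=\sum_{i\in Y}b_i\le\sum_{i\notin Y}b_i$. Put $c_i=b_i$ for $i\in Y$. For $i\notin Y$, choose integers $0\le c_i\le b_i$ with sum $m$. Apply Theorem 1 to the weights $c_i/b$ on $Y$ and $-c_i/b$ on $\bar Y$. This gives a chain $(X_k)$ in $\mathcal X$, and hence an order on $[n]$.

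For $s\in\{0,1\}^m$, cut $s$ into consecutive substrings of lengths $c_i$, for $i\in Y$ taken in this order. Let $\mu_Y(s)$ be the product of the variables indexed by these substrings. Define $\mu_{\bar Y}(s)$ in the same way, padding each substring with zeros to length $b_i$. Put
$$P_Y=\sum_{s\in\{0,1\}^m}\mu_Y(s)\,\mu_{\bar Y}(s).$$
The matrix $M_Y(P_Y)$ contains a $2^m\times2^m$ permutation matrix.

We claim that $P_Y$ is a specialisation of $P_\xi$. After the parts in $X_k$ have been read, the two sides $Y$ and $\bar Y$ have each specified a prefix of $s$. By the choice of chain, the lengths of these prefixes differ by at most $Kb$. Let $\alpha$ store the bits by which the longer prefix extends the shorter one.

For an edge $e$ from $(X_k,\alpha)$ to $(X_{k+1},\alpha')$ that reads part $i$, set $\xi_{e,a}=1$ when all of the following hold:

- $\alpha$ has the length prescribed by $X_k$, and $a$ is zero after its first $c_i$ bits;
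- those $c_i$ bits agree with $\alpha$ wherever they specify the same positions of $s$;
- $\alpha'$ is the resulting stored string.

Set all other coefficients to $0$. The nonzero terms then correspond bijectively to the strings $s$, so the program computes $P_Y$.

**All partitions.** It follows that, for each $Y$, some maximal minor of $M_Y(P_\xi)$ is a nonzero polynomial in $\xi$. Its degree is at most $n2^{nb}$. The product of these minors over all $Y$ is nonzero and has degree at most $n2^{n(b+1)}<|\mathbb F|$. So it is nonzero at some point with coordinates in $\mathbb F$, and this point gives the required $P$.

For the last assertion, take all $b_i=1$ and substitute $x_{i,0}=1$ and $x_{i,1}=x_i$. The coefficient matrices are unchanged, and each variable occurs in at most one label on each path. ∎

## 7. What remains open

The exponent in Theorem 1 is very large, and I have not tried to optimise it. The true exponent of $N(n)$ is unknown. The family is chosen at random, so an explicit construction is still missing. I also do not know whether the isotropy assumption can be dropped for $d\ge2$.

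## References

- **[AKV]** N. Alon, M. Kumar, B. L. Volk. Unbalancing sets and an almost quadratic lower bound for syntactically multilinear arithmetic circuits. *Combinatorica* 40 (2020).
- **[BRVV]** N. Bhatnagar, D. Randall, V. Vazirani, E. Vigoda. Random bichromatic matchings. *Algorithmica* 50 (2008).
- **[DMPY]** Z. Dvir, G. Malod, S. Perifel, A. Yehudayoff. Separating multilinear branching programs and formulas. STOC 2012.
- **[FLSY]** T. B. Fabris, N. Limaye, S. Srinivasan, A. Yehudayoff. Multilinear algebraic branching programs and the min-partition rank method. CCC 2026; ECCC TR26-001.
- **[FP]** A. Frieze, W. Pegden. Subexponential mixing for partition chains on grid-like graphs. arXiv, June 2022.
- **[GS]** V. S. Grinberg, S. V. Sevast'yanov. Value of the Steinitz constant. *Functional Analysis and Its Applications* 14 (1980).
- **[K]** D. Kush. An unconditional barrier for proving multilinear algebraic branching program lower bounds. arXiv:2604.00746; ECCC TR26-043.
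- **[LST]** N. Limaye, S. Srinivasan, S. Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. FOCS 2021.
- **[R]** R. Raz. Separation of multilinear circuit and formula size. *Theory of Computing* 2 (2006).
- **[RY]** R. Raz, A. Yehudayoff. Balancing syntactically multilinear arithmetic circuits. *Computational Complexity* 17 (2008).
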